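\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Property (T) for Mapping Class Groups]
{A Proof that Mapping Class Groups of Large Genus have Kazhdan's Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mapping class group of a surface of sufficiently large genus, with any number of punctures and boundary components, has Kazhdan's property (T).

As an application, we prove in large genus Ivanov's conjecture that subgroups of finite index have finite abelianization. These subgroups also have Serre's property FA, and at most one end relative to any subgroup.
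\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact connected oriented surface. The mapping class group $\Mod(S)$ consists of the isotopy classes of orientation-preserving homeomorphisms of $S$ that fix $\partial S$ pointwise. It is generated by finitely many Dehn twists $T_c$. Our reference for these groups is \cite{FM}. A finitely generated group has \emph{property (T)} if and only if each of its isometric actions on a Hilbert space has a fixed point \cite{BHV}.

Ivanov asked whether mapping class groups have property (T), and whether their finite index subgroups have finite abelianization (see \cite{Ivanov}). The second statement, which follows from the first, is known as Ivanov's conjecture. Both fail in genus two \cite{McCarthy}. In higher genus, finiteness of the abelianization is known for subgroups containing the Torelli group \cite{Hain} or the Johnson kernel \cite{Putman}, and, in large genus, for those containing a term of the lower central series of the Torelli group \cite{EH}. Putman and Wieland \cite{PW} translated the conjecture into a statement about the homology of finite covers, which Landesman and Litt \cite{LL} proved when the covering group is small compared with the genus. Property (T) is known for $\mathrm{Aut}(F_n)$, $n \geq 5$ \cite{KNO, KKN}, and for the Brin--Thompson groups $nV$ with $n$ large \cite{FSS}. For quotients of mapping class groups, see \cite{Nowak}.

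We prove the following theorem.

\begin{theorem} \label{main}
There is an integer $g_0$ such that the mapping class group of every oriented surface of genus at least $g_0$, with any finite number of punctures and boundary components, has property (T).
\end{theorem}

\begin{corollary} \label{cor}
Let $G$ have finite index in one of these groups. Then $G$ has finite abelianization and property FA, and the number of ends $e(G,H)$ is at most $1$ for every subgroup $H \leq G$.
\end{corollary}

By \cite{PW}, the Putman--Wieland conjecture follows in large genus as well. Our proof passes to limits, and we do not obtain a value for $g_0$. An unpublished preprint \cite{Andersen} from 2007 announced that mapping class groups do not have property (T). The question has continued to be treated as open, and Theorem \ref{main} contradicts that announcement in large genus.

The starting point is Farley's paper \cite{Farley} on Thompson's groups. There the relative ends come from a cocycle whose values are combinations of cosets of the subgroup that acts trivially on an interval. Property FA comes from an argument of Ken Brown: an element of small support commutes with a large group, which must act trivially on its axis, and so there is no axis. We apply these ideas to Hilbert spaces. The small element becomes the group of a four-holed sphere or one-holed torus $A \subseteq S$, and its axis becomes a holomorphic $1$-form. The values of this form are fixed by every mapping class supported off $A$ (Lemma \ref{local}). Such vectors have $2^k$ almost orthogonal translates under $k$ commuting twists (Lemma \ref{combs}), while these twists move a suitable point by an amount that is only polynomial in $k$. This forces the form to vanish, unless its area is carried by the part of the spectrum of a twist that is very close to $1$. An extremal choice of the action excludes that possibility.

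Several other ingredients are borrowed. The passage from an isometric action to a holomorphic map follows Mok \cite{Mok}, Korevaar--Schoen \cite{KS}, and Shalom \cite{Shalom}. Lemma \ref{central} is a quantitative form of an observation used in \cite{Bridson, Putman}. The Euler number of Section \ref{general} is modelled on the Toledo invariant of \cite{BIW}, and Lemma \ref{ineq} is a version of Faber's inequalities for nef divisors on moduli space (see \cite{GKM}). The averaging in Lemma \ref{combs} is the usual one for spreadable sequences (compare \cite{GK}).

\section{Generalities About Affine Isometries} \label{general}

Hilbert spaces are complex, and inner products are linear in the first variable. An \emph{isometry} of $\HH$ is a map $gx = U_g x + b_g$ with $U_g$ unitary. If an orthogonal projection $P$ commutes with the linear parts of an action, then $x \mapsto U_g x + Pb_g$ is the \emph{projected action} on $P\HH$.

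\subsection{Admissible isometries}

Let $U$ be unitary. For $v \in \HH$, let $\nu_v$ be the spectral measure of $v$ in the variable $\theta \in (-\pi, \pi]$, and set
$$ |v|_U^2 = \int |1 - e^{i\theta}|^{-1} \, d\nu_v(\theta) \in [0, \infty]. $$
This is infinite if $\nu_v$ has an atom at $0$. Let $Q_\eta$ be the spectral projection of $U$ for $|\theta| \geq \eta$. We have $\|v\|^2 \leq 2|v|_U^2$, and
\begin{equation} \label{easy}
|(U-1)w|_U^2 \leq 2\|w\|^2, \quad |(1-Q_\eta)(U-1)w|_U^2 \leq \eta \|w\|^2, \quad |Bv|_U \leq \|B\| \, |v|_U
\end{equation}
for every bounded operator $B$ commuting with $U$. We write $|v|_g$ when $U = U_g$. An isometry $g$ is \emph{admissible} if $|gx - x|_g < \infty$ for one point $x$, and hence, by (\ref{easy}), for all. An isometry with a fixed point is admissible, and so is any projection of an admissible isometry.

\begin{lemma} \label{commuting}
Let $g_1, \ldots, g_r$ be commuting admissible isometries. Let $P$ be the projection onto the vectors fixed by all $U_{g_j}$, and let $P_\epsilon$ be the joint spectral projection for $\max_j |\theta_j| \geq \epsilon$.
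\begin{enumerate}
\item Each $g_j$ acts trivially on $P\HH$, and $P_\epsilon$ increases to $1-P$ as $\epsilon \to 0$.
\item The $g_j$ have a unique common fixed point $p_\epsilon$ in $P_\epsilon \HH$. It is fixed by the projection of any isometry that commutes with all $g_j$.
\item Every element of $\langle g_1, \ldots, g_r \rangle$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Admissibility gives $Pb_{g_j} = 0$, and (1) follows. For (2), split $P_\epsilon \HH$ into joint spectral subspaces on each of which some $U_{g_j} - 1$ is invertible. Finally, let $g = \prod g_j^{n_j}$. Then $Pb_g = 0$ and $P_\epsilon b_g = (1 - U_g)p_\epsilon$, so
$$ |P_\epsilon b_g|_g^2 = \int |1 - e^{i \sum n_j \theta_j}| \, d\nu_{p_\epsilon} \leq \sum_j |n_j| \, |b_{g_j}|_{g_j}^2 . $$
Letting $\epsilon \to 0$ proves (3).
\end{proof}

\begin{lemma} \label{central}
Let $T = \prod_{i=1}^r [s_{2i-1}, s_{2i}]$ be a product of commutators of isometries, and suppose that $T$ commutes with each $s_i$. Then $T$ is admissible, and $|b_T|_T \leq C_r \max_i \|b_{s_i}\|$, where $C_r$ depends only on $r$.
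\end{lemma}

\begin{proof}
Let $Z = \langle s_1, \ldots, s_{2r} \rangle$. The projection of $T$ to $\ker(U_T - 1)$ is translation by a vector $v$, which is fixed by the linear part of $Z$. Thus $s \mapsto \langle b_s, v \rangle$ is a homomorphism on $Z$. It vanishes on $T$, so $v = 0$.

Let $Q$ be the spectral projection of $U_T$ for $[\epsilon, \pi/2]$ or for $[-\pi/2, -\epsilon]$. The unique fixed point $p$ of $T$ in $Q\HH$ is fixed by $Z$. Set $\chi(s) = \im \langle U_s p, p \rangle$. Then $\chi(s^{-1}) = -\chi(s)$, and
$$ |\chi(st) - \chi(s) - \chi(t)| = |\im \langle (U_t - 1)p, (U_s^{-1} - 1)p \rangle| \leq \|b_s\| \, \|b_t\|. $$
It follows that $|\chi(T)|$ is at most a constant times $\max \|b_{s_i}\|^2$. Since $\chi(T) = \int \sin\theta \, d\nu_p$, we have $|Qb_T|_T^2 \leq \sqrt{2} \, |\chi(T)|$. Now let $\epsilon \to 0$. The range $|\theta| > \pi/2$ contributes at most $\|b_T\|^2$.
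\end{proof}

\subsection{Canonical lifts}

Set $\omega(u,v) = \im \langle v, u \rangle$ and $\vartheta = \frac{1}{2}\omega(x, dx)$. The form $d\vartheta = \omega$ restricts to the area form on each holomorphic curve. The \emph{lifts} of an isometry $g$ are the maps
$$ (x,t) \longmapsto \big( gx, \; t - \tfrac{1}{2}\omega(b_g, U_g x) + \kappa \big), \qquad \kappa \in \mathbb{R}, $$
of $\HH \times \mathbb{R}$. They preserve $dt + \vartheta$, and form a central extension of the isometry group by $\mathbb{R}$. If lifts of $g$ and $h$ have constants $\kappa$ and $\kappa'$, then their product has constant
\begin{equation} \label{law}
\kappa + \kappa' - \tfrac{1}{2}\omega(b_g, U_g b_h).
\end{equation}
The \emph{canonical lift} $\hat{g}$ of an admissible isometry is the one with constant
$$ \kappa(g) = \frac{1}{4} \int \cot(\theta/2) \, d\nu_{b_g}(\theta). $$
Note that $|\kappa(g)| \leq \frac{1}{2}|b_g|_g^2$. If $gp = p$, then $\kappa(g) = \frac{1}{2}\im \langle U_g p, p \rangle$, and so $\hat{g}$ fixes $\{p\} \times \mathbb{R}$ pointwise.

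Consider a relation $g_1 \cdots g_r = 1$ in which each factor is given either as an admissible isometry or as a commutator. Replace the former by their canonical lifts and the latter by commutators of lifts. The product is a real number, the \emph{defect} of the relation.

\begin{lemma} \label{lifts}
\begin{enumerate}
\item Defects add over an invariant orthogonal splitting of $\HH$. A relation between isometries with a common fixed point has defect $0$.
\item Canonical lifts are preserved by conjugation. The map $g \mapsto \hat{g}$ is a homomorphism on any group generated by commuting admissible isometries.
\item In the setting of Lemma \ref{commuting}, a relation between isometries commuting with all $g_j$ has the same defect in $\HH$ and in $P\HH$.
\item If $g_1 g_2 g_3 = 1$ and the $g_i$ are admissible, then the defect is at most $\sum_i |g_i x - x|_{g_i}^2$, for any $x \in \HH$.
\end{enumerate}
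\end{lemma}

\begin{proof}
(1) is clear from the formulas. By dominated convergence, the constants computed in $P_\epsilon \HH$ converge to those computed in $(1-P)\HH$. Thus (3) follows from (1) and Lemma \ref{commuting}. The same argument gives the homomorphism property in (2), as well as invariance under conjugation by a translation: in both cases the two lifts being compared fix the same line over $P_\epsilon \HH$, and are trivial over $P\HH$. Invariance under conjugation by a unitary operator is immediate. For (4), we can now assume that $x = 0$. By (\ref{law}), the defect is $\sum \kappa(g_i) - \frac{1}{2}\omega(b_{g_1}, U_{g_1}b_{g_2})$, and the bound follows.
\end{proof}

\subsection{The area of a holomorphic curve}

\begin{lemma} \label{cusp}
Let $g$ be admissible, and let $\phi: \{ \im \tau > 0 \} \to \HH$ be holomorphic, with $\phi(\tau + 1) = g\phi(\tau)$ and with $\phi'$ bounded for $\im \tau \geq 1$. Let $a(y, y')$ be the integral of $\|\phi'\|^2$ over $0 < \re \tau < 1$, $y < \im \tau < y'$. Let $y = \im \tau \geq \delta > 0$, and let $v = g\phi(\tau) - \phi(\tau)$. Then, for a constant $C_\delta$ depending only on $\delta$:
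\begin{enumerate}
\item $a(y, \infty) < \infty$;
\item $|v|_g^2 \leq C_\delta \, a(y - \delta, \infty)$;
\item $|N_\eta v|_g^2 \leq C_\delta \, \eta \, a(y - \delta, y)$, where $N_\eta$ is the spectral projection of $U_g$ for $-\eta \leq \theta < 0$, and $\eta \leq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U_g = e^{2\pi i H}$, where the spectral measure of $H$ is concentrated on $[0,1)$. The function $e^{-2\pi i H \tau}\phi'(\tau)$ is periodic, so
$$ \phi'(\tau) = \sum_{n} e^{2\pi i (H+n)\tau} v_n, \qquad v_n = \int_{\tau}^{\tau+1} e^{-2\pi i (H+n)\tau'} \phi'(\tau') \, d\tau'. $$
Projecting to $H \leq 1 - \epsilon$ and letting $\im \tau \to \infty$, we find that $v_n = 0$ for $n < 0$. Hence
\begin{equation} \label{series}
v = \sum_{n \geq 0} \frac{U_g - 1}{2\pi i (H+n)} \, e^{2\pi i (H+n)\tau} v_n,
\end{equation}
where for $n = 0$ the quotient equals $1$ on $\ker H$. Let $\nu_n$ be the spectral measure of $v_n$ for $H$. The terms with $n \geq 1$ sum to a vector in the range of $U_g - 1$, so admissibility implies that $\int s^{-1} d\nu_0(s) < \infty$. By Parseval's identity, $a(y, \infty) = \sum a_n(y)$, where
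$$ a_n(y) = \int \frac{e^{-4\pi(s+n)y}}{4\pi(s+n)} \, d\nu_n(s). $$
This proves (1). Since $|e^{2\pi i s} - 1| \leq 2\pi(s+n)$, the $n$th term $w_n$ of (\ref{series}) satisfies $|w_n|_g^2 \leq 2a_n(y) \leq 2e^{-4\pi n \delta} a_n(y - \delta)$. Summing gives (2). On the range of $N_\eta$ we have $s \geq 1/2$ and $|e^{2\pi i s} - 1| \leq \eta$, so $|N_\eta w_n|_g^2 \leq C_\delta \, \eta \, e^{-4\pi n\delta}(a_n(y - \delta) - a_n(y))$. This gives (3).
\end{proof}

Let $Z$ be a closed oriented surface with finitely many points removed, and let its deck group $\pi_1(Z)$ act on $\HH$ so that peripheral elements are admissible. We let $\eu(Z)$ denote the defect of a standard relation $\prod [\alpha_i, \beta_i] \prod \gamma_j = 1$, where the $\gamma_j$ run counterclockwise around the punctures. This is the Euler number of the central extension, relative to its canonical splittings at the punctures, and it does not depend on the generators. If $Z$ is cut along disjoint simple curves that act admissibly, then $\eu(Z)$ is the sum of the Euler numbers of the pieces. Indeed, by Lemma \ref{lifts}(2), the lifts used on the two sides of a curve cancel.

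\begin{proposition} \label{area}
Suppose in addition that $Z$ is a Riemann surface of finite type, and that $\phi: \widetilde{Z} \to \HH$ is holomorphic and equivariant. Suppose that $d\phi/d\tau$ is bounded near each puncture, where $e^{2\pi i \tau}$ is a local coordinate. Then the area $\int_Z \phi^*\omega$ equals $\eu(Z)$.
\end{proposition}

\begin{proof}
Remove the discs $\im \tau > y$, and cut the rest of $Z$ into a polygon whose boundary, read clockwise, spells the standard relation. Lift the image of this boundary to a path in $\HH \times \mathbb{R}$ along which $dt + \vartheta = 0$. By Stokes's theorem, $t$ increases by the area of the polygon.

The lifted path of each generator determines a lift of that generator, namely the one carrying its initial point to its terminal point. The area is therefore the value of the standard relation on these lifts. The choice of lifts does not affect the commutators. For $\gamma_j$, put the origin at $\phi(iy)$. The constant of the lift in question is then $-\int_{iy}^{iy+1} \phi^*\vartheta$. This tends to $0$ as $y \to \infty$, because $\phi' \to 0$ by Lemma \ref{cusp}(1) and the mean value inequality. The constant of the canonical lift tends to $0$ by Lemma \ref{cusp}(2). The result follows on letting $y \to \infty$.
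\end{proof}

\section{Holomorphic Maps on Teichm\"uller Space} \label{teich}

From now on, surfaces are compact, connected, oriented, and of negative Euler characteristic. A \emph{subsurface} $R \subseteq S$ lies in the interior of $S$ and has no null-homotopic boundary curve. We call its boundary curves \emph{holes}, and write $S - R$ for the closure of its complement, which may be disconnected and may contain annuli. Let $\TT(S)$ be the Teichm\"uller space of $S$, with the boundary components regarded as punctures. The quotient $\Gamma(S)$ of $\Mod(S)$ by the boundary twists is the pure mapping class group of this punctured surface.

\subsection{Tame maps}

We recall the local structure of the Deligne--Mumford compactification \cite{ACG, HK}. For a multicurve $\sigma$, the quotient $\TT(S)/\langle T_c : c \in \sigma \rangle$ is the complement of a normal crossing divisor in a complex manifold $\QQ_\sigma$, on which the stabilizer of $\sigma$ acts. The deepest stratum of the divisor is the product of the Teichm\"uller spaces of the pieces of $S$ cut along $\sigma$. Around each of its points there is a \emph{chart}: a closed polydisc with coordinates $q_c = e^{2\pi i \tau_c}$ $(c \in \sigma)$ and $z$, in which the divisor is $\prod q_c = 0$. We choose the handedness of twists so that $T_c$ acts by $\tau_c \mapsto \tau_c + 1$. These are orbifold charts for the compactified moduli space.

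Moreover, $\Gamma(S)$ has a torsion-free normal subgroup $\Gamma'$ of finite index such that $Y = \TT(S)/\Gamma'$ has a smooth projective compactification $\overline{Y}$, on which $\Gamma(S)/\Gamma'$ acts, and whose charts are obtained by extracting roots of the $q_c$ \cite{Looijenga, BP}. We use this only in genus at least $5$.

A \emph{tame map} on $S$ consists of an isometric action of $\Gamma(S)$ on a Hilbert space $\HH$ and an equivariant holomorphic map $f: \TT(S) \to \HH$, such that: i) every Dehn twist is admissible, and ii) in every chart, the partial derivatives of $f$ with respect to $\tau$ and $z$ are bounded. We make three remarks about this definition.

First, i) is automatic in genus at least $5$. Cutting along a curve $c$ leaves a piece of genus at least $3$, whose mapping class group is perfect \cite[\S 5.1]{FM} and has $T_c$ in its center. So Lemma \ref{central} applies.

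Second, let $\psi$ be one of the partial derivatives in ii), and suppose only that it grows polynomially in $\im \tau$. The function $\log \|\psi\|$ is periodic and plurisubharmonic. Applying the maximum principle to $\log \|\psi\| - \epsilon \sum \im \tau_c$, we see that
\begin{equation} \label{max}
\mbox{$\|\psi\|$ is bounded by its maximum on the distinguished boundary of the chart.}
\end{equation}
That boundary is the image of a compact subset of $\TT(S)$.

Third, an algebraic family of punctured curves of type $S$ over a curve $Z$ gives an equivariant map $\widetilde{Z} \to \TT(S)$. Suppose that the peripheral monodromies are products of commuting twists. Near a puncture of $Z$ the family then extends to a map into a chart, so Proposition \ref{area} applies to the composition with $f$. We speak of the \emph{area of $f$ over $Z$}.

\begin{proposition} \label{exist}
If $S$ has genus at least $5$ and $\Gamma(S)$ does not have property (T), then there is a non-constant tame map on $S$.
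\end{proposition}

\begin{proof}
By Shalom's theorem \cite[Theorem 6.1]{Shalom}, a finitely generated group without property (T) has an isometric action on a Hilbert space with no sequence of almost fixed points. Take such an action of $\Gamma = \Gamma(S)$, on a separable complex space $\HH$. The manifold $Y$ has a complete K\"ahler metric which, in each chart, is comparable to $\sum y_j^{-2}|d\tau_j|^2 + |dz|^2$, where $\tau_j = x_j + iy_j$ \cite[\S 3]{Zucker}. We average it over $\Gamma/\Gamma'$.

We first build an equivariant map of finite energy. The local monodromies $g_j$ in a chart of $\overline{Y}$ are commuting powers of twists, so they are admissible. Write $U_{g_j} = e^{2\pi i H_j}$ with $|H_j| \leq 1/2$, take $p_\epsilon$ from Lemma \ref{commuting}, and set
$$ \Phi(\tau, z) = \lim_{\epsilon \to 0} \Big( 1 - \exp\big( 2\pi \sum_j (iH_j x_j - |H_j| y_j) \big) \Big) p_\epsilon. $$
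The norms $\| \, |H_j|^{1/2} p_\epsilon \|$ are bounded, by admissibility. So the limit exists locally uniformly with all derivatives, and $\Phi$ is equivariant for the $g_j$. Its energy on the chart is finite, because $\int_0^\infty s^2 e^{-4\pi |s| y} \, dy = |s|/4\pi$.

Suppose that $\Phi$ and $\Phi'$ are two such local maps, defined near one point of $\overline{Y}$. The function $u = \|\Phi - \Phi'\|$ is single-valued, and $du$ is square integrable. Apply Hardy's inequality
$$ \int_1^\infty u^2 y^{-2} \, dy \leq C \int_1^2 u^2 \, dy + C \int_1^\infty (u')^2 \, dy $$
in each variable $y_j$ in turn. It shows that $u$ is square integrable near the point. A smooth partition of unity on $\overline{Y}$ has bounded differentials on $Y$, so it patches the local maps into a $\Gamma'$-equivariant map of finite energy. Averaging gives a $\Gamma$-equivariant map $\Phi: \TT(S) \to \HH$ of finite energy on $Y$.

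Now $d\Phi$ is an $L^2$ form on $Y$ with values in a flat unitary bundle. Let $\xi$ be its component orthogonal to the differentials of compactly supported sections. Then $\xi$ is closed, coclosed, smooth, and $\Gamma$-equivariant. If $\xi$ were $0$, there would be $\Gamma$-equivariant maps with energy tending to $0$. By the Poincar\'e inequality on a compact domain, their mean values over a fixed ball would be almost fixed points. So $\xi \neq 0$.

The K\"ahler Laplacian preserves types, so $\xi^{1,0}$ and $\xi^{0,1}$ are harmonic $L^2$ forms. Since $Y$ is complete, the usual integration by parts with cut-off functions shows that they are closed. (In a flat local frame, regularity and the K\"ahler identities are statements about scalar forms, so the rank of the bundle plays no role.) Replacing $\HH$ by its conjugate if necessary, we can assume that $\xi^{1,0} \neq 0$. Then $\xi^{1,0} = df$ for a non-constant holomorphic map $f: \TT(S) \to \HH$, which is equivariant for a new action with the same linear part. Since $df$ is in $L^2$, the mean value inequality bounds its coefficients in a chart by a multiple of $\prod y_j$. By (\ref{max}), $f$ is tame.
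\end{proof}

\begin{lemma} \label{restrict}
Let $f$ be a tame map on $S$, and let $R \subseteq S$ be a subsurface. Let $P$ be the projection onto the vectors fixed by the linear parts of the twists about the holes of $R$. Each point $w$ in the Teichm\"uller space of $S - R$ (annuli being ignored) determines a tame map $f_{R,w}: \TT(R) \to P\HH$ for the projected action. Moreover:
\begin{enumerate}
\item $gf_{R,w} = f_{R,gw}$ for $g \in \Mod(S - R)$;
\item relations in $\Mod(R)$ have the same defect in $\HH$ and in $P\HH$;
\item for $X \in \TT(R)$, there is a compact set $K \subseteq \TT(S)$, depending on $X$ and $w$ but not on $f$, such that $\|f_{R,w}(X)\| \leq \max_K \|f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be the multicurve determined by the non-peripheral holes. Its twists act trivially on $P\HH$, so $Pf$ is defined on the complement of the divisor in $\QQ_\sigma$. It grows at most logarithmically near the divisor, and therefore extends holomorphically. Let $f_{R,w}$ be the restriction of the extension to $\TT(R) \times \{w\}$. If $\sigma'$ is a multicurve in $R$, the bounds on the derivatives of $Pf$ in a chart of $\QQ_{\sigma \cup \sigma'}$ persist where $q_c = 0$ for all $c \in \sigma$. So $f_{R,w}$ is tame. Statement (1) holds by continuity, (2) is Lemma \ref{lifts}(3), and (3) is the maximum principle.
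\end{proof}

We fix a choice of $w$ for each $R \subseteq S$, and call $f_R = f_{R,w}$ the \emph{restriction} of $f$ to $R$.

\subsection{Lanterns and handles}

A \emph{lantern} is a subsurface that is a sphere with four holes, and a \emph{handle} is one that is a torus with one hole. Such a subsurface $A$ carries a relation
$$ T_x T_y T_z T_{\partial A}^{-1} = 1 \qquad \mbox{or} \qquad (T_x T_y)^6 \, T_{\partial A}^{-1} = 1, $$
respectively, where $T_{\partial A}$ is the product of the twists about the holes. Given a tame map $f$, let $\alpha(A)$ be the defect of this relation. Let $\HH_A$ be the space of vectors fixed by the linear part of $\Mod(S - A)$, and let $P_A$ be the projection onto it. It commutes with the linear part of $\Mod(A)$.

\begin{lemma} \label{local}
Let $A$ be a lantern or a handle.
\begin{enumerate}
\item $\alpha(A) \geq 0$, with equality if and only if $f_A$ is constant. The number $\alpha(A)$ depends only on the $\Mod(S)$-orbit of $A$, and it is unchanged when $f$ is restricted to a subsurface containing $A$.
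\item A tame map on $A$ whose action has a fixed point is constant.
\item The derivative of $f_A$ takes its values in $\HH_A$, and the relation of $A$ has defect $\alpha(A)$ for the projected action on $\HH_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a lantern, let $Z$ be its moduli space, a sphere with three punctures. For a handle, let $Z$ be the base of a general pencil of plane cubics, with the twelve singular fibers removed. In both cases the standard relation of $\pi_1(Z)$ maps to the relation of $A$ in $\Gamma(A)$. By Proposition \ref{area} and Lemma \ref{restrict}(2), $\alpha(A)$ is the area of $f_A$ over $Z$. Together with Lemma \ref{lifts}, this gives (1) and (2).

Let $g \in \Mod(S - A)$. The map $gf_{A,w} - f_{A,w} = f_{A,gw} - f_{A,w}$ is tame for the linear action of $\Mod(A)$, so it is constant by (2). Thus $U_g$ fixes the derivative of $f_A$. It follows that $(1 - P_A)f_A$ is constant. Its value is a fixed point of $\Mod(A)$, and (3) follows from Lemma \ref{lifts}(1).
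\end{proof}

Let $p$ be a boundary component of $S$, and let $Z$ be a Riemann surface of type $S$ with the puncture $p$ filled in. Suppose that $\chi(Z) < 0$. Letting $p$ move gives a family over $Z$, whose monodromy is the point-pushing homomorphism. If $\Pi \subseteq Z$ is a pair of pants, then placing $p$ in $\Pi$ turns $\Pi$ into a lantern $A_\Pi \subseteq S$.

\begin{lemma} \label{fiber}
The area of $f$ over $Z$ is $\sum \alpha(A_\Pi)$, where $\Pi$ runs over any pants decomposition of $Z$.
\end{lemma}

\begin{proof}
Pushing $p$ along a simple loop gives a quotient of two commuting twists, which is admissible. So the area is $\eu(Z) = \sum \eu(\Pi)$. By Lemma \ref{lifts}(3), $\eu(\Pi)$ can be computed in the target of $f_{A_\Pi}$. Point-pushing identifies $\pi_1(\Pi)$ with $\Gamma(A_\Pi)$, and the moduli space of $A_\Pi$ with the interior of $\Pi$, preserving orientation. So $\eu(\Pi) = \alpha(A_\Pi)$.
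\end{proof}

For the rest of this section, $S$ has genus at least $8$. The lanterns with connected complement form one orbit; let $\ell = \ell(f)$ be the value of $\alpha$ on them. A lantern has \emph{type $W$} if its complement has two components, and the component $W$ meets just one hole. We allow $W$ to be a collar of a component of $\partial S$. The lanterns of type $W$ lie in one orbit; when there are any, let $\ell_W$ be the value of $\alpha$ on them. We write $\ell_1$ for $\ell_W$ when $W$ is a handle. Let $h$ be the value of $\alpha$ on handles, and set
$$ \lambda = \lambda(f) = h + 12\ell - \ell_1. $$
The numbers $\ell$, $\ell_1$, $h$, and $\lambda$ are unchanged by restriction to a subsurface of genus at least $8$.

\begin{lemma} \label{ineq}
\begin{enumerate}
\item If $W$ has positive genus, then $\ell_W \leq 2\ell$. In particular, $\lambda \geq h + 10\ell$.
\item For any lantern $A$, $\alpha(A)$ is at most four times the largest of $\ell$ and the numbers $\ell_W$ for which $W$ is a component of $S - A$.
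\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ have holes $p$, $1$, $2$, $q$, and suppose that $q$ meets a component $B$ of $S - A$ of positive genus. Remove from $B$ a pair of pants with holes $q$, $3$, $4$, in such a way that the remainder $B'$ is connected. Adding these pants to $A$ gives a sphere $R$ with holes $p, 1, 2, 3, 4$. Let $A_{ij} \subseteq R$ be a lantern obtained by removing a pair of pants containing the holes $i$ and $j$; we take $A_{34} = A$. Applying Lemma \ref{fiber} to $f_R$, with two different pants decompositions, we get
$$ \alpha(A) \leq \alpha(A_{34}) + \alpha(A_{12}) = \alpha(A_{24}) + \alpha(A_{13}). $$
In the complement of $A_{24}$, the surface $B'$ is joined to the component of $S - A$ that meets the hole $2$. The same holds for $A_{13}$ and the hole $1$.

For (1), take $B = W$. Both $A_{24}$ and $A_{13}$ then have connected complement.

For (2), note that $S - A$ has at most four components, of total genus at least $5$. Let $B$ be one of genus at least $2$. If at least two holes of $A$ miss $B$, call two of them $1$ and $2$. In each of $A_{24}$ and $A_{13}$, fewer holes miss the component containing $B'$. After at most two such steps, we reach at most four lanterns, in each of which at most one hole misses that component. Each has connected complement, or has type $W$ for a component $W$ of $S - A$.
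\end{proof}

\begin{lemma} \label{handle}
If $\ell(f) = 0$, then $\lambda(f) = 0$.
\end{lemma}

\begin{proof}
By Lemma \ref{ineq}(1), it suffices to show that $h = 0$. Choose a chain of four curves, with twists $T_1, \ldots, T_4$. Let $A \subseteq R$ be regular neighborhoods of the first two and the first three curves, so that $A$ is a handle and $R$ is a torus with two holes. Let $\HH'$ be the target of $f_R$. Let $K \leq \Gamma(R)$ be the normal subgroup obtained by pushing one hole. It contains $T_3 T_1^{-1}$.

Cutting $R$ along a non-separating curve gives a lantern, each of whose complementary components meets two holes. Its value of $\alpha$ is $0$, by Lemma \ref{ineq}(2). So Lemma \ref{fiber} shows that $f_R$ is constant as the hole moves, and $K$ fixes a point of $\HH'$. Let $V \subseteq \HH'$ be the space of vectors fixed by the linear part of $K$. The fixed point of $K$ in $\HH' \ominus V$ is unique, so it is fixed by $\Mod(R)$. By Lemma \ref{local}(2), the projection of $f_A$ to $\HH' \ominus V$ is constant. Since $\HH_A \subseteq \HH'$, Lemma \ref{local}(3) shows that the derivative of $f_A$ lies in the $\Mod(A)$-invariant space $V' = V \cap \HH_A$.

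The vectors of $V'$ are fixed by $u = T_3 T_1^{-1}$ and by $T_4$, acting linearly. Since $uT_4u^{-1} = T_3 T_4 T_3^{-1} = T_4^{-1} T_3 T_4$, they are fixed by $T_3$, and hence by $T_1$. As $T_1$ is admissible, its projected action on $V'$ is trivial. But $T_1$ normally generates $\Mod(A)$. So the projection of $f_A$ to $V'$ is constant as well, and $h = 0$.
\end{proof}

\subsection{Limits of tame maps}

\begin{lemma} \label{bound}
For each compact set $K \subseteq \TT(S)$ there is a constant $C_K$ with the following property. If $f$ is tame and $\alpha \leq M$ on all lanterns and handles, then $\|df\|^2 \leq C_K M$ on $K$.
\end{lemma}

\begin{proof}
We use the presentation of Gervais and Luo \cite{Gervais, Luo}. The group $\Mod(S)$ is generated by all Dehn twists, subject to the following relations: twists about disjoint curves commute, $T_{T_x(y)} = T_x T_y T_x^{-1}$ when $x$ and $y$ meet once, and the relations of lanterns and handles hold. Relations of the first two kinds have defect $0$, by Lemma \ref{lifts}(2). Thus any fixed relation between twists has defect at most a fixed multiple of $M$.

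Let $u \in Y$. By Bertini's theorem, there are smooth one-dimensional linear sections of $\overline{Y}$ through $u$, transverse to the boundary, whose tangent lines span the tangent space at $u$. Their peripheral monodromies are powers of twists. By Proposition \ref{area}, the area of $f$ over each is the defect of a fixed relation between twists, and nearby sections give the same relation. The mean value inequality, applied on discs in these sections, bounds $\|df\|^2$ by a multiple of $M$ near $u$. Finitely many such neighborhoods cover the image of $K$.
\end{proof}

Limits in $j$ will be taken along a fixed non-principal ultrafilter. The number $\ell$ need not be continuous under such limits. The next proposition says that it can only jump upward, and that the jump measures the spectrum of a twist near $1$.

\begin{proposition} \label{limit}
Let $f_j$ be tame maps on $S$, with $\alpha$ uniformly bounded on all lanterns and handles. There are a tame map $F$ on $S$ and a number $m \geq 0$ such that
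$$ \lambda(F) = \lim_j \lambda(f_j) \qquad \mbox{and} \qquad \ell(F) = m + \lim_j \ell(f_j). $$
If $c$ is a non-separating curve, $X \in \TT(S)$, and $x_j = f_j(X)$, then
\begin{equation} \label{mass}
\lim_{\eta \to 0} \, \lim_j \, |(1 - Q_\eta)(T_c x_j - x_j)|_{T_c}^2 = 2m.
\end{equation}
If instead $x_j = (f_j)_R(X)$, where $R$ is a subsurface containing $c$ and $X \in \TT(R)$, then the left side of (\ref{mass}) is at most $2m$.
\end{proposition}

\begin{proof}
Choose the origins so that all $f_j$ vanish at one point of $\TT(S)$. By Lemma \ref{bound}, the $f_j$ are uniformly bounded on compact sets. In particular, the translation parts of each group element are bounded. We obtain an action on the ultraproduct of the Hilbert spaces, and an equivariant map $F = (f_j)$. It is holomorphic by Cauchy's estimates, and it is tame by (\ref{max}).

Let $T$ be a twist. Let $\nu_j$ and $\nu$ be the spectral measures of $b_T$ in the $j$th action and in the limit, and let $\kappa_j(T)$ and $\kappa(T)$ be the constants of the canonical lifts. Then $\nu_j \to \nu$ weakly on the circle, and $\int |1 - e^{i\theta}|^{-1} d\nu_j$ is bounded by Lemma \ref{central}. Hence
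$$ m(T) := \lim_j \kappa_j(T) - \kappa(T) = \frac{1}{4} \lim_{\eta \to 0} \lim_j \int_{|\theta| < \eta} \cot(\theta/2) \, d\nu_j. $$
By (\ref{law}), products of lifts commute with limits. So $m(T)$ depends only on the conjugacy class of $T$. Let $m$ be its value for non-separating curves, and $m_1$ its value for boundaries of handles. Counting the twists in the three relations, we find that
\begin{align*}
\lim \ell(f_j) &= \ell(F) + 3m - 4m, \\
\lim \ell_1(f_j) &= \ell_1(F) + 3m - 3m - m_1, \\
\lim h(f_j) &= h(F) + 12m - m_1.
\end{align*}
This gives the formulas for $\lambda(F)$ and $\ell(F)$.

By (\ref{easy}), the left side of (\ref{mass}) is unchanged when the $x_j$ are moved by a bounded amount, and the same is true of the part coming from $\theta < 0$. Apply Lemma \ref{cusp}(3) to $f_j$ along the $\tau_c$-direction in a chart of $\QQ_{\{c\}}$. The areas that appear there are taken over a fixed compact set, so they are bounded. Thus the range $\theta < 0$ contributes nothing to (\ref{mass}) or to $m$. Since $\cot(\theta/2)\,|1 - e^{i\theta}| \to 2$ as $\theta$ decreases to $0$, we obtain (\ref{mass}), and in particular $m \geq 0$.

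In the last statement, the points $x_j$ are bounded by Lemma \ref{restrict}(3). The vector $T_c x_j - x_j$ is the sum of $(U_{T_c} - 1)x_j$ and a projection of $b_{T_c}$, so the claim follows from (\ref{easy}).
\end{proof}

\section{A proof that mapping class groups have property (T)} \label{proofT}

Let $k \geq 2$ and $\zeta = e^{2\pi \sqrt{-1}/3}$. In this section, $i$ is an index modulo $3$. Let $\Sigma_k$ be a large disc in $\mathbb{C}$ with a small hole at each of the $3k+3$ points $r\zeta^i$, $1 \leq r \leq k+1$. This configuration determines a point $X_k \in \TT(\Sigma_k)$. We use the following subsurface and curves:
\begin{itemize}
\item $A$ is the lantern $\Sigma_k \cap \{ |z| \leq 3/2 \}$;
\item $c_i$ bounds a thin neighborhood of the segment $[\zeta^{i+1}, \zeta^{i+2}]$;
\item $d_{i,r}$ bounds a thin neighborhood of the segment $[\zeta^i, (r+1)\zeta^i]$, for $1 \leq r \leq k$.
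\end{itemize}
The $c_i$ are the three interior curves of a lantern relation in $A$. The $3k$ curves $d_{i,r}$ are taken pairwise disjoint, and $d_{i,r}$ is disjoint from $c_i$.

An embedding $\Sigma_k \subseteq S$ is \emph{good} if $S - \Sigma_k$ is connected, or if it consists of a connected surface together with a collar of a component of $\partial S$, attached along the hole at $1$.

\begin{lemma} \label{combs}
Given $k \geq 2$ and $0 < \eta \leq 1$, there is a number $g(k, \eta)$ with the following property. Let $S$ have genus at least $g(k, \eta)$, let $\Sigma_k \subseteq S$ be good, and let $\Mod(S)$ act unitarily on $\HH$. Let $Q_\eta$ be the spectral projection of $T_{c_i}$, and set $L_i = \prod_{r=1}^k \frac{1}{2}(1 + T_{d_{i,r}})$. Then
$$ \| Q_\eta P_A L_i \|^2 \leq 2^{1-k}. $$
\end{lemma}

\begin{proof}
Write $c = c_i$ and $d_r = d_{i,r}$. Let $a$ be the outer hole of $A$, and let $p$, $y_1$, $y_2$ be the holes at $\zeta^i$, $2\zeta^i$, $3\zeta^i$. Let $B$ be the component of $S - A$ that meets $a$. In the pair of pants bounded by $a$, $c$, and $p$, there is a single isotopy class of arcs from $a$ to $a$ that separate $p$ from $c$. A \emph{comb} is a sequence of disjoint simple closed curves, each meeting $A$ in just one such arc, listed in order from $p$ toward $c$, whose union does not separate $B$.

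The sequence $(d_1, \ldots, d_k)$ is a comb, and a subsequence of a comb is a comb. Combs of length $n$ exist if the genus is at least $3n+3$, since $A$ then extends to a good copy of $\Sigma_n$. Two combs of the same length can be isotoped to agree in $A$. They then give two non-separating arc systems in $B$ with the same endpoints. By the change of coordinates principle, they differ by an element of $\Mod(B)$. Consequently,
\begin{equation} \label{same}
\mbox{$P_A T_{e_1}^{n_1} \cdots T_{e_r}^{n_r} P_A$ does not depend on the comb $(e_1, \ldots, e_r)$.}
\end{equation}
Set $\Theta = P_A T_{d_1} P_A$. This operator commutes with $T_c$.

Let $u$ bound a thin neighborhood of $[2\zeta^i, 3\zeta^i]$, and let $v$ be the outer boundary of a thin neighborhood of $A \cup [\zeta^i, 2\zeta^i]$. The lanterns with holes $d_2, p, y_1, y_2$ and $v, c, p, y_1$ give relations
$$ T_{d_1} T_{d'} T_u = T_{d_2} T_p T_{y_1} T_{y_2}, \qquad T_a T_{d_1} T_{d''} = T_v T_c T_p T_{y_1}. $$
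Here $d'$ surrounds $p$ and $y_2$, and $d''$ surrounds $c$ and $y_1$. Each of $d'$, $d''$ misses $c$, crosses $a$ twice, and is a comb of length one. The twists about $a$, $p$, $u$, $v$, $y_1$, $y_2$ fix $\HH_A$ pointwise. So the two relations imply that
\begin{equation} \label{theta}
P_A T_{d_1}^{-1} T_{d_2} P_A = \Theta \qquad \mbox{and} \qquad \Theta = T_c \Theta^*.
\end{equation}

Let $n \geq k$, and suppose that there is a comb $(e_1, \ldots, e_{2n})$. Let $\xi \in \HH_A$ be a unit vector, and put $\rho = \langle \Theta\xi, \xi \rangle$. By (\ref{same}) and (\ref{theta}), $\langle T_{e_s}\xi, T_{e_r}\xi \rangle = \rho$ whenever $r < s$. Let $\xi'$ and $\xi''$ be the averages of the first $n$ and the last $n$ of the vectors $T_{e_r}\xi$. Then $\langle \xi'', \xi' \rangle = \rho$ and $\|\xi'' - \xi'\|^2 = 2(1 - \re \rho)/n$. Therefore
$$ |\im \rho| = |\im \langle \xi'' - \xi', \xi' \rangle| \leq 2/\sqrt{n}. $$
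It follows that $\|\Theta - \Theta^*\| \leq 4/\sqrt{n}$. But $\Theta - \Theta^* = (1 - T_c^{-1})\Theta$, so $\|\Theta Q_\eta\| \leq 8/(\eta\sqrt{n})$.

Now suppose that $Q_\eta \xi = \xi$. The average of the vectors $T_e \xi$ over any comb of length $n$ then has norm at most $\delta$, where $\delta^2 = 1/n + 8/(\eta\sqrt{n})$. For $I \subseteq \{1, \ldots, k\}$, let $T_I = \prod_{r \in I} T_{d_r}$. If $r \in I - J$, then
$$ \langle T_I \xi, T_J \xi \rangle = \langle T_{d_r}\xi, w\xi \rangle, $$
where $w$ is a word in the twists $T_{d_s}$, $s \neq r$. By (\ref{same}), we can compute this number using any comb of length $k$. Take these combs inside one of length $k - 1 + n$, letting the $r$th curve run over $n$ consecutive curves while the others stay fixed. Averaging shows that $|\langle T_I \xi, T_J \xi \rangle| \leq \delta$. By symmetry, this holds whenever $I \neq J$.

Since $L_i = 2^{-k} \sum_I T_I$ is normal, $\|L_i^* \xi\|^2 = \|L_i \xi\|^2 \leq 2^{-k} + \delta$. Choose $n$ so that $\delta \leq 2^{-k}$, and take adjoints.
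\end{proof}

\begin{proposition} \label{big}
There is an absolute constant $C$ with the following property. Let $S$ have genus at least $g(k, \eta)$, and let $\Sigma_k \subseteq S$ be good. Let $f$ be a tame map on $S$, with $\alpha \leq M$ on the lanterns in $\Sigma_k$. Let $f'$ be a tame map on $\Sigma_k$ obtained from $f$ by one or more restrictions, and let $x = f'(X_k)$. Then
$$ \alpha(A) \leq 2 \sum_i |(1 - Q_\eta)(T_{c_i}x - x)|_{T_{c_i}}^2 + Ck^8 (2^{-k} + \eta) M. $$
\end{proposition}

\begin{proof}
The letter $C$ will denote various absolute constants. Regard $f'$ as a function on the universal cover of the space of configurations of $3k+3$ points in $\mathbb{C}$. When one point moves and the others are fixed, the area of $f'$ is at most $(3k+1)M$, by Lemma \ref{fiber}. So the partial derivatives of $f'$ have norm at most $C\sqrt{kM}$ wherever the points are at least $1/2$ apart.

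The twist about $d_{i,r}$ is realized by rotating the points $\zeta^i, \ldots, (r+1)\zeta^i$ once around their midpoint. The points remain at least $1$ apart, and each of the $r+1$ moving points travels at most $\pi k$. Thus
$$ \|T_{d_{i,r}} x - x\| \leq Ck^3 \sqrt{M}. $$
Next, slide $\zeta^{i+1}$ straight toward $\zeta^{i+2}$ until their distance is $1/2$. This moves $x$ by at most $C\sqrt{kM}$. The open unit disc about $\zeta^{i+2}$ contains none of the remaining points, and the monodromy around its center is $T_{c_i}$. By Lemma \ref{cusp}(2) and (\ref{easy}),
$$ |T_{c_i} x - x|_{T_{c_i}} \leq C\sqrt{kM}. $$

Let $\mu_i$ be the affine map $\prod_r \frac{1}{2}(1 + T_{d_{i,r}})$ of the target of $f'$. Its linear part is $L_i$. The three maps $\mu_i$ commute with each other, and $\mu_i$ commutes with $T_{c_i}$. Set $x_i = \mu_{i+1}\mu_{i+2}x$ and $o = \mu_0 \mu_1 \mu_2 x = \mu_i x_i$. The bounds above show that each of
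$$ \|o - x\|, \qquad \|x_i - x\|, \qquad |T_{c_i}x_i - x_i|_{T_{c_i}} $$
is at most $Ck^4\sqrt{M}$.

The target of $f'$ contains $\HH_A$, which we define using the whole surface $S$. In the projected action on $\HH_A$, the twist $T_{c_i}$ displaces the point $P_A o$ by
$$ v_i = P_A(T_{c_i}o - o) = P_A L_i (T_{c_i}x_i - x_i). $$
The operator $Q_\eta P_A L_i$ commutes with the linear part of $T_{c_i}$. So Lemma \ref{combs} and (\ref{easy}) give
\begin{align*}
|Q_\eta v_i|_{T_{c_i}}^2 &\leq C \, 2^{-k} k^8 M, \\
|(1 - Q_\eta) v_i|_{T_{c_i}}^2 &\leq 2\,|(1 - Q_\eta)(T_{c_i}x - x)|_{T_{c_i}}^2 + 2\eta \|o - x\|^2.
\end{align*}
Finally, $\alpha(A) \leq \sum_i |v_i|_{T_{c_i}}^2$, by Lemma \ref{local}(3) and Lemma \ref{lifts}(4).
\end{proof}

\begin{proposition} \label{lambda}
If the genus of $S$ is sufficiently large, then $\lambda(f) = 0$ for every tame map $f$ on $S$.
\end{proposition}

\begin{proof}
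Let $R_8 \subseteq R_9 \subseteq \cdots$ be surfaces with one boundary component, where $R_n$ has genus $n$. Every surface of genus greater than $n$ contains $R_n$. So, if the proposition fails, then by restricting and rescaling we find tame maps with $\lambda = 1$ on every $R_n$. Let $\beta_n$ be the supremum of $\ell$ over all such maps on $R_n$. By Lemma \ref{ineq}, $0 \leq \beta_n \leq 1/10$, and restriction shows that $\beta_{n+1} \leq \beta_n$. Let $\beta = \lim \beta_n$. Choose tame maps $f_j$ on $R_j$ with $\lambda(f_j) = 1$ and $\ell(f_j) \to \beta$.

For $n < j$, let $f_{j,n}$ be obtained from $f_j$ by restricting successively to $R_{j-1}, \ldots, R_n$. If a lantern lies in $R_n$, then any component of its complement in $R_j$ that meets just one hole has positive genus. By Lemma \ref{ineq}, the maps $f_{j,n}$ therefore have $\alpha \leq 1$ on all lanterns and handles. Apply Proposition \ref{limit} for each fixed $n$. We obtain a tame map $F_n$ on $R_n$ and a number $m_n \geq 0$ with
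$$ \lambda(F_n) = 1, \qquad \ell(F_n) = \beta + m_n. $$
By the definition of $\beta_n$, we have $m_n \leq \beta_n - \beta$, which tends to $0$. On the other hand, the last statement of Proposition \ref{limit} shows that $m_n \leq m_{n+1}$. Hence $m_n = 0$ for all $n$.

Fix $k$, and choose $n$ and an embedding $\Sigma_k \subseteq R_n$ with connected complement. For fixed $\eta$ and large $j$, apply Proposition \ref{big} to $f_j$, taking $f'$ to be the restriction of $f_{j,n}$. Here $\alpha(A) = \ell(f_j)$, and the curves $c_i$ are non-separating. Take the limit in $j$, and then let $\eta \to 0$. By Proposition \ref{limit},
$$ \beta \leq 12 m_n + Ck^8 2^{-k} = Ck^8 2^{-k}. $$
Since $k$ was arbitrary, $\beta = 0$. But now $\ell(F_8) = 0$ and $\lambda(F_8) = 1$, which contradicts Lemma \ref{handle}.
\end{proof}

\begin{theorem} \label{constant}
If the genus of $S$ is sufficiently large, then every tame map on $S$ is constant, however many boundary components $S$ has.
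\end{theorem}

\begin{proof}
Suppose that $f_j$ is a non-constant tame map on $S_j$, where the genus of $S_j$ tends to infinity. By Proposition \ref{lambda} and Lemma \ref{ineq}(1), we can assume that $\lambda$, $\ell$, and $h$ vanish for each $f_j$. By Lemma \ref{bound}, $\alpha$ is positive on some lantern. By Lemma \ref{ineq}(2), we can rescale $f_j$ so that the largest of the finitely many values $\ell_W$ is $1$, and then $\alpha \leq 4$ on all lanterns. A surface $W$ attaining the maximum has genus $0$, by Lemma \ref{ineq}(1). After restricting to $S_j - W$, we can assume that $W$ is a collar of a boundary component.

Fix $k$. Let $R$ have genus $3k+8$ and two boundary components, and choose a good embedding $\Sigma_k \subseteq R$ in which the hole at $1$ is parallel to the first of them. For large $j$, embed $R$ in $S_j$ so that this boundary component bounds $W$. Then $\Sigma_k$ is good in $S_j$, and $\alpha(A) = 1$.

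Apply Proposition \ref{limit} to the maps $(f_j)_R$. The limit has $\lambda(F) = 0$, so $\ell(F) = 0$ by Lemma \ref{ineq}(1), and therefore $m = 0$. The curves $c_i$ are again non-separating. As in the previous proof, Proposition \ref{big} gives $1 \leq 4Ck^8 2^{-k}$. This is false for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{exist} and Theorem \ref{constant}, there is $g_0$ such that $\Gamma(S)$ has property (T) whenever $S$ has genus at least $g_0$. The group $\Mod(S)$ is a perfect central extension of $\Gamma(S)$. A central extension of a group with property (T) has property (T) if its abelianization is finite \cite[Theorem 1.7.11]{BHV}, so $\Mod(S)$ has property (T). Replacing some boundary components by punctures passes to a quotient, and allowing the punctures to be permuted passes to a finite extension. Both operations preserve property (T).
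\end{proof}

\section{Proof that finite index subgroups have at most one relative end} \label{ends}

The deductions in this section are standard; see \cite{NR} for the one concerning ends.

\begin{proof}[Proof of Corollary \ref{cor}]
Property (T) passes to the finite index subgroup $G$. It implies that the abelianization of $G$ is finite \cite{BHV}, and that $G$ has property FA \cite{Watatani}.

Suppose that $e(G,H) \geq 2$. By Sageev's criterion \cite{Sageev} (see also \cite{Farley}), there is a set $E \subseteq G/H$ such that $E$ and its complement are infinite, and $gE \triangle E$ is finite for all $g \in G$. The group $G$ then acts by isometries on the affine space $\chi_E + \ell^2(G/H)$, where $\chi_E$ is the characteristic function of $E$. A fixed point is a constant function whose difference from $\chi_E$ is square summable. So $E$ or its complement is finite, a contradiction.
\end{proof}

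\end{document}
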